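\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\IR}{\mathbb R}
\newcommand{\IT}{\mathbb T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\par\smallskip\noindent}
\newcommand{\qed}{\hfill$\blacksquare$\par\medskip}

\begin{document}

\begin{center}
{\Large\bf Absolute continuity of the spatial profile\\[1mm]
for systems of non-linear stochastic heat equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent{\bf Abstract.} Let $u$ solve a system of heat equations on the circle, driven by
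multiplicative space-time white noise with a smooth, uniformly elliptic coefficient $\sigma$.
At a fixed time, the profile $x\mapsto u(t,x)$ has the same quadratic variation as the Brownian
motion of the metric $g=(\sigma\sigma^{\top})^{-1}$. We prove that its law is absolutely
continuous with respect to the Brownian loop measure of $g$ if and only if $g$ is the Hessian of
a function. The two measures are then equivalent. The condition always holds for a single
equation. A local version covers equations on the line, including super-Brownian motion and
stepping stone models away from the degeneracies of $\sigma$. The proof combines a Taylor
expansion with repeated integration by parts on a sequence of lattices.
\medskip

\noindent{\bf AMS Subject Classification}\\
{\sl Primary}: 60H15, 60G30.\\
{\sl Secondary}: 60H07, 60G17, 58J65.

\section{Introduction}

This paper deals with the system of stochastic heat equations
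\begin{equation}\label{spde}
\Big(\frac{\partial}{\partial t}-\frac{\partial^2}{\partial x^2}\Big)u(t,x)
=\sqrt2\,\sigma(u(t,x))\dot W(t,x)+b(u(t,x)),\qquad u(0,\cdot)=u_0,
\end{equation}
where $x\in\IT=\IR/\mathbb Z$, $u_0\in\mathcal C(\IT;\IR^m)$, and $\dot W$ is an $\IR^m$-valued
space-time white noise. Our standing hypothesis is the following.
\begin{itemize}
\item[(H)] The map $\sigma:\IR^m\to\IR^{m\times m}$ is smooth, and bounded together with all
its derivatives. The matrix $a=\sigma\sigma^\top$ is uniformly positive definite. The drift
$b$ is bounded and Lipschitz.
\end{itemize}
We write $G_r$ for the kernel of $e^{r\partial_x^2}$ and for the corresponding operator.
Equation (\ref{spde}) has a unique continuous mild solution (see \cite{walsh}).

Endow $\IR^m$ with the Riemannian metric $g=a^{-1}$. Let $d_g$ be its distance, and let
$p_r(y,z)$ be the heat kernel of $\frac12\Delta_g$ with respect to the Riemannian volume. The
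{\it Brownian loop measure} is the $\sigma$-finite measure $\mu$ on $\mathcal C(\IT;\IR^m)$ whose
marginal at the points $x_j=j\eta$, $\eta=2^{-n}$, $j\in\mathbb Z/2^n\mathbb Z$, is
\[
\mu_n(dh)=\prod_j p_\eta(h_j,h_{j+1})\,\sqrt{\det g(h_j)}\,dh_j .
\]
For a compact interval $J$, let $\mu_J$ be the law of the diffusion $dX=\sigma(X)\,dB$ indexed
by $J$, with standard Gaussian initial distribution. If $J$ is a proper arc of $\IT$, Girsanov's
theorem and the positivity of $p_r$ show that the image of $\mu$ under restriction to $J$ is
equivalent to $\mu_J$.

We shall need two classical facts about $p_r$.

\begin{theorem}\label{hk}
For $r\in\,]0,1]$ we have $p_r(y,z)\le Cr^{-m/2}\exp(-|y-z|^2/(Cr))$. Moreover, for every $R$
there is $\varepsilon>0$ such that, for $|y|\le R$ and $|y-z|\le\varepsilon$,
\[
p_r(y,z)=(2\pi r)^{-m/2}e^{-d_g(y,z)^2/(2r)}\big(\omega_0(y,z)+r\,\omega_1(r,y,z)\big).
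\]
Here $\omega_0$ is smooth, $\omega_0=1+O(|y-z|^2)$, and $\omega_1$ is bounded together with its
first derivatives in $(y,z)$.
\end{theorem}
For the upper bound, see \cite{friedman}. The expansion is proved, with derivatives, in
\cite{ludewig} for compact manifolds. It carries over to our case, because changing the metric
far from $y$ and $z$ alters $p_r(y,z)$ and its derivatives by $O(e^{-c/r})$.

We ask whether the whole profile $u(t)=u(t,\cdot)$ has a density. Its quadratic variation is
$\int a(u(t,x))\,dx$ (see \cite{pt} for $m=1$), so the natural reference measure is $\mu$. When
$\sigma$ is constant the answer is elementary. After removing $b$ by Girsanov's theorem, one
compares two sequences of independent Gaussian Fourier coefficients, and finds that the law of
$u(t)$ is equivalent to $\mu$.

For non-constant $\sigma$ much less is known. For a single equation, the vectors
$(u(t,y_1),\dots,u(t,y_k))$ have smooth densities \cite{bp,chn}, and small spatial increments
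are to first order those of a Brownian motion multiplied by $\sigma(u)$ \cite{fkm,hp}. Neither
fact decides the question. On each of the $\eta^{-1}$ intervals of length $\eta$, the
non-Gaussian correction has relative size $\eta^{1/2}$. The squares of these corrections add up
to a quantity of order one at every dyadic scale, so the problem is critical.

One non-constant case is understood, namely $m=1$ and $\sigma(u)=u$, where $\log u$ solves the
KPZ equation. Brownian motion is then invariant up to a height shift \cite{bg}, and Corwin and
Hammond \cite{ch} proved local Brownian absolute continuity of the narrow wedge solution. These
results use the special structure of that equation. For equations with additive noise, laws at
a fixed time have been compared with Gaussian measures in \cite{ms,mrs,cht,hkn}. In particular,
\cite{mrs} treats Burgers equations up to, but not including, the regularity of the KPZ
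equation. To our knowledge, the question has been open for a general $\sigma$, even when $m=1$.

Theorem \ref{main} answers it for every $m$. Define the open set
\[
\cN=\{y:\ \partial_\alpha g_{\beta\gamma}(y)\ne\partial_\beta g_{\alpha\gamma}(y)
\text{ for some }\alpha,\beta,\gamma\}.
\]
By Poincar\'e's lemma, $\cN$ is empty exactly when $g$ is the matrix of second derivatives of a
function. In that case the law of $u(t)$ is equivalent to $\mu$. Otherwise it is singular on
the profiles that visit $\cN$.

One step of our approach parallels an idea in Sanz-Sol\'e's study \cite{ss} of the density of the three
dimensional stochastic wave equation. There, a Taylor expansion isolates one term whose norm is
too large. That term is integrated by parts before it is estimated, and this improves the
exponent (see \cite[Remark 2.1]{ss}). Here we expand the drift of a lattice diffusion
that is reversible for $\mu_n$. The expansion yields the discrete Laplacian, a quadratic term
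$S$ of size $\eta^{-1}$, and a remainder of size $\eta^{-1/2}$. The term $S$ is too large.
However, its effect on the law depends only on its divergence. When $\cN=\emptyset$, integration
by parts shows that $S$ has nearly the same divergence as a field of size $\eta^{-1/2}$. We then
steer the lattice process towards $u$, refining the lattice as time approaches $t$.

Several ideas are borrowed. Correcting an error after a delay, so as to match only the
terminal values, is the time-shifted Girsanov method of \cite{ms,mrs}. Coe, Hairer and Tolomeo
\cite{cht} combined it with an auxiliary non-linear dynamics that preserves the reference
measure. The form of $S$ is the discretization of the KPZ non-linearity in \cite{sasp}, and the
symmetry that we use is a pointwise version of the trilinear condition for coupled KPZ equations
\cite{fh}. The reversible diffusion is a lattice analogue of the equation studied in
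\cite{bghz}. Finally, the dyadic structure of the next lemma comes from the second order
Boltzmann--Gibbs principle of \cite{gj}.

Let $\zeta_1,\zeta_2,\dots$ be independent standard Gaussian vectors in $\IR^m$. Set $z_0=0$ and
$z_k=\zeta_1+\dots+\zeta_k$. The divergence of a vector field $w=(w_k)_{k\ge1}$ with respect to
the law of $(z_k)$ is
\[
\delta^0w=\sum_k\big[\partial_{z_k}\!\cdot w_k+w_k\cdot(z_{k+1}-2z_k+z_{k-1})\big].
\]

\begin{lemma}\label{ibp}
Let $P(z_1,z_2)$ be a polynomial of degree at most five. Assume that $E[P|z_2]$ has no Hermite
component of order less than $d$. Then, for every power of two $L\ge2$,
\[
P=P_L+\sum_{l=1,2,4,\dots,L/2}\delta^0w^l,\qquad w^l_k=\Big(1-\frac{|k-l|}{l}\Big)_+f_l .
\]
Here $L^{d/2}P_L$ is a polynomial in $z_L/\sqrt L$, and $l^{(d-1)/2}f_l$ is an $\IR^m$-valued
polynomial in $(z_l,z_{2l})/\sqrt l$. Their degrees are at most five. Their coefficients are
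linear functions of $P$, bounded uniformly in $l$ and $L$.
\end{lemma}

\noindent{\it Proof:} Set $P_1=P$ and $P_l=E[P|z_l]$ for $l\ge2$. Conditioning on $z_l$ replaces
$\zeta_1$ and $\zeta_2$ by $z_l/l$ inside Wick products. This proves the assertion on $P_L$.

The vectors $\xi=(2z_l-z_{2l})/\sqrt{2l}$ and $\xi'=z_{2l}/\sqrt{2l}$ are independent and
standard. The difference $P_l-P_{2l}$ is a polynomial in $(\xi,\xi')$ with coefficients
$O(l^{-d/2})$. By the Markov property, its mean in $\xi$ is zero. Inverting the
Ornstein--Uhlenbeck operator in $\xi$, we write it as $\partial_\xi\cdot f-\xi\cdot f$, where
$f$ is a polynomial with coefficients $O(l^{-d/2})$. Put $f_l=\sqrt{l/2}\,f$. Summation by parts
gives
\[
\delta^0w^l=\partial_{z_l}\!\cdot f_l+f_l\cdot(z_{2l}-2z_l)/l=\partial_\xi\cdot f-\xi\cdot f,
\]
and we sum over $l$. \qed

We close this section with some notation for lattices. A lattice function $h=(h_j)$ is identified
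with the step function equal to $h_j$ on the cell $[x_j-\frac\eta2,x_j+\frac\eta2[$. Set
$\Delta_\eta h_j=\eta^{-2}(h_{j+1}-2h_j+h_{j-1})$. Let $G^n_r$ be the operator on $L^2(\IT)$ that
averages over cells and then applies $e^{r\Delta_\eta}$. The local limit theorem gives
\[
|G^n_r(x,y)-G_r(x,y)|\le C\eta\,(r+|x-y|^2)^{-1},\qquad \eta^2\le r\le1 .
\]
Indeed, it suffices to compare the Fourier transforms $\exp(-4r\eta^{-2}\sin^2(k\eta/2))$ and
$e^{-rk^2}$, as well as their second derivatives, and to periodize. For $r\le\eta^2$, $G^n_r$ is
a Markov kernel bounded by $\eta^{-1}$, with second moment $O(\eta^2)$. Therefore the difference
$\tilde G_r=G^n_r-G_r$ satisfies, for $r\le1$,
\begin{equation}\label{llt}
\begin{gathered}
\|\tilde G_r\|_{L^2\to L^2}\le C(1\wedge\eta r^{-1/2}),\qquad
\int_0^1\!\!\int_\IT\tilde G_s(x,y)^2\,dy\,ds\le C\eta,\\
\int_\IT|\tilde G_r(x,y)|\,|x-y|^{1/2}dy\le C(\eta^{1/2}\wedge\eta r^{-1/4}).
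\end{gathered}
\end{equation}

\section{Main Result}

In this section $\|\cdot\|_q$ is the norm of $L^q(\Omega)$ and $\|\cdot\|$ is that of
$L^2(\IT)$. Repeated Greek indices are summed, and constants may change from line to line.

\begin{theorem}\label{main}
Assume {\rm(H)}. Let $t>0$ and $u_0\in\mathcal C(\IT;\IR^m)$.
\begin{itemize}
\item[(a)] If $\cN=\emptyset$, and in particular if $m=1$, the law of $u(t)$ is equivalent
to $\mu$.
\item[(b)] If $\cN\neq\emptyset$, then for every proper closed arc $J$ the path $u(t)|_J$ meets
$\cN$ with positive probability. The law of $u(t)|_J$, restricted to the paths that meet $\cN$,
is singular with respect to $\mu_J$.
\end{itemize}
Hence the law of $u(t)$ is absolutely continuous with respect to $\mu$ if and only if
$(\sigma\sigma^\top)^{-1}$ is a Hessian.
\end{theorem}

In case (a), the profile is therefore a semimartingale in $x$ on each proper arc, and it has
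every almost sure property of the diffusion $X$. The result can be localized both in space and
in the values of the solution.

\begin{corollary}\label{local}
Let $\sigma$ and $b$ be Borel and locally bounded. Assume that $\sigma$ is smooth and invertible
on a convex open set $\mathcal O\subset\IR^m$, and define $\cN$ within $\mathcal O$. Let $u$ be a
continuous adapted solution of the equation in (\ref{spde}), in the sense of distributions, on
$]0,T]\times{\rm D}$, where ${\rm D}\subset\IR$ is an open interval. Fix $t\in\,]0,T]$ and a
compact interval $J\subset{\rm D}$. Restrict $\mu_J$ and the law of $u(t)|_J$ to the paths that
stay in $\mathcal O$.

If $\cN=\emptyset$, this law is absolutely continuous with respect to $\mu_J$. In general, its
restriction to the paths that meet $\cN$ is singular with respect to $\mu_J$.
\end{corollary}

Absolute continuity thus holds for $\sigma(y)=y$ and for super-Brownian motion,
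$\sigma(y)=\sqrt y$, with $\mathcal O=\,]0,\infty[$. It also holds for the stepping stone model
with $m+1$ types, where $a={\rm diag}(y)-yy^\top$ on the open simplex. In this case $g$ is the
Hessian of $\sum_{\alpha=0}^m y_\alpha\log y_\alpha$, with $y_0=1-y_1-\dots-y_m$. For mutually
catalytic branching, $a=y_1y_2\,{\rm Id}$, the set $\cN$ is the whole open quadrant and we
obtain singularity.
\medskip

\noindent{\it Proof of Theorem \ref{main}:} By Girsanov's theorem we may assume that $b=0$. Let
$\Pi_t(f,\cdot)$ be the law of $u(t)$ when $u_0=f$. Step 1 is used for both statements. Steps
2--4 prove (a), and Step 5 proves (b).

\head{Step 1: changing the initial condition}
Equivalence of transition probabilities is classical for such equations (see \cite{pz}). We
prove a localized form, which will also give the corollary.

\begin{lemma}\label{steer}
Let $J$ be a closed arc or $\IT$ itself, let $J'$ be a neighbourhood of $J$, and let $\vartheta$
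be a stopping time. Let $U$ be a continuous mild solution of
$(\partial_s-\partial_x^2)U=F+\sqrt2\,\Sigma\dot W$ on $[0,t]\times\IT$. Assume that $F$ and
$\Sigma$ are predictable, that $U(0)$, $F$ and $\Sigma$ are bounded by a constant, and that
$\Sigma=\sigma(U)$ on $[0,\vartheta[\,\times J'$. Then, for every $f$, the law of $U(t)|_J$ on
$\{\vartheta\ge t\}$ is absolutely continuous with respect to the image of $\Pi_t(f,\cdot)$ under
restriction to $J$.
\end{lemma}

\noindent{\it Proof:} Set $s_n=t(1-2^{-n})$ and $\tau_n=s_{n+1}-s_n$. For $y\ge0$, let $J_y$ be
the set of points within distance $\varepsilon/(1+y)$ of $J$, where $\varepsilon$ is such that
$J_0\subset J'$. Starting from $e(0)=f-U(0)$, solve successively on the intervals
$[s_n,s_{n+1}]$ the equation
\begin{align*}
(\partial_s-\partial_x^2)e&=c-F+\sqrt2\,1_{\{s<\vartheta\}}(\sigma(U+e)-\Sigma)\dot W,\\
c(s)&=-\tau_n^{-1}G_{s-s_n}\big(1_{J_n}e(s_n)\big).
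\end{align*}
In the mild formula, $e(s_n)$ and $c$ together contribute
$G_{s-s_n}[(1-\frac{s-s_n}{\tau_n}1_{J_n})e(s_n)]$. Hence $\sup_x\|e(s,x)\|_2$ grows by at most
$C\tau_n^{1/4}$ on the $n$-th interval, and it stays bounded.

Let $\epsilon_n$ and $M(y)$ be the suprema of $\|e(s,x)\|_2$ over $\{s_n\}\times J_n$ and over
$[s_n,s_{n+1}]\times J_y$, respectively. Take $y\in\{n,n+\frac13,n+\frac23\}$. The distance from
$J_{y+1/3}$ to the complement of $J_y$ is at least of order $n^{-2}$, so this complement
contributes $O(\tau_n)$ to the mild formula on $J_{y+1/3}$. On $J_y$, the noise coefficient is
bounded by $C|e|$. Thus
\[
M(y+\tfrac13)\le\epsilon_n+C\tau_n+C\tau_n^{1/4}M(y),\qquad
\epsilon_{n+1}\le C\tau_n+C\tau_n^{1/4}M(n+\tfrac23).
\]
It follows that $\epsilon_{n+1}\le C\tau_n^{1/4}\epsilon_n+C\tau_n^{3/4}$, and so
$\epsilon_n\le C\tau_n^{3/4}$. In particular,
$E\int_0^t\|c\|^2ds\le\sum_n\epsilon_n^2/\tau_n<\infty$.

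Let $v$ solve (\ref{spde}) with drift $c$ and initial value $f$. Then $v=U+e$ before
$\vartheta\wedge t$. Hence $v(t)=U(t)$ on $J$ whenever $\vartheta\ge t$. If we switch $c$ off when
$\int\|c\|^2ds$ reaches $k$, Girsanov's theorem shows that the law at time $t$ is equivalent to
$\Pi_t(f,\cdot)$. Letting $k\to\infty$ finishes the proof. \qed

Taking $J=\IT$, we see that the null sets of $\Pi_t(f,\cdot)$ do not depend on $f$. By the Markov
property they do not depend on $t>0$ either. We may therefore work with the single measure
$\nu=\Pi_1(0,\cdot)$. It charges every non-empty open set, since $\Pi_t(f,\cdot)$ concentrates at
$f$ as $t\downarrow0$.

\head{Step 2: expansion of a lattice drift}
Assume that $\cN=\emptyset$. The Christoffel symbols of $g$ are then
$\Gamma^\alpha_{\beta\gamma}=\frac12a^{\alpha\lambda}\partial_\lambda g_{\beta\gamma}$. We regard
this array, computed in Cartesian coordinates, as a tensor field. After lowering its upper index
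it is totally symmetric. With
$({\rm tr}\,\Gamma)^\alpha=\Gamma^\alpha_{\beta\gamma}a^{\beta\gamma}$, we have
\begin{equation}\label{hess}
((\partial_\gamma a)g)^\alpha_\beta=-2\Gamma^\alpha_{\beta\gamma},\qquad
{\rm div}\,a=-2\,{\rm tr}\,\Gamma,\qquad
a\,\partial\log\sqrt{\det g}={\rm tr}\,\Gamma .
\end{equation}

Fix $R\ge4$ and a small $\kappa>0$, and define
\[
\cU_n=\{h:\ |h_j|<R\ \text{ and }\ |h_i-h_j|<\eta^{-\kappa}|x_i-x_j|^{1/2}\ \text{ for all }i\ne j\}.
\]
We write $O_*(A)$ for a quantity bounded on $\cU_n$ by $C_RA\eta^{-C_0\kappa}$, where $C_0$ is an
absolute constant. The notation is used finitely many times, so we can choose $\kappa$ such that
$C_0\kappa<1/100$ throughout. The integer $n$ is large, depending on $R$.

Let $\rho$ be the Lebesgue density of $\mu_n$. The divergence of a vector field $Y$ with respect
to $\mu_n$ is $\delta Y=\rho^{-1}\sum_j\partial_{h_j}\!\cdot(\rho Y_j)$. It does not depend on the
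choice of coordinates. Set
\[
\bar h_j=\tfrac1{12}(h_{j-1}+10h_j+h_{j+1}),\qquad
\mathcal L\phi=\frac1{\eta\rho}\sum_j\partial_{h_j}\!\cdot\big(\rho\,a(\bar h_j)\,\partial_{h_j}\phi\big).
\]
The drift of the symmetric operator $\mathcal L$ is
\[
D_j=\eta^{-1}\big[a(\bar h_j)\,\partial_{h_j}\log\rho+\tfrac56({\rm div}\,a)(\bar h_j)\big].
\]
The goal of this step is to find a smooth vector field $Y$ such that
\begin{equation}\label{goal}
D_j-Y_j=\Delta_\eta h_j+O_*(\eta^{-1/2}),\qquad \delta Y=O_*(\eta^{-13/10}).
\end{equation}

\head{The quadratic term}
Let $\log_y$ be the inverse of the exponential map at $y$. Then
$\log_y(y+\xi)=\xi+\frac12\Gamma(\xi,\xi)+O(|\xi|^3)$. Consider the tangent vectors at $h_j$
\[
v=v_j=\eta^{-1}\log_{h_j}h_{j+1},\qquad \bar v=\bar v_j=-\eta^{-1}\log_{h_j}h_{j-1}.
\]
Both are $O_*(\eta^{-1/2})$. By Theorem \ref{hk}, the Riemannian gradient of
$\log\prod_kp_\eta(h_k,h_{k+1})$ in the variable $h_j$ equals $v-\bar v+O_*(\eta^{1/2})$.
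Taylor's formula and (\ref{hess}) give
\begin{align*}
\eta^{-1}(v-\bar v)&=\Delta_\eta h_j+\tfrac12\Gamma(v,v)+\tfrac12\Gamma(\bar v,\bar v)+O_*(\eta^{-1/2}),\\
a(\bar h_j)g(h_j)&={\rm Id}-\tfrac\eta6\,\Gamma(v-\bar v,\cdot)+O_*(\eta).
\end{align*}
By (\ref{hess}) again, the volume factor in $\rho$ and the last term of $D_j$ contribute
$(1-\frac53)\eta^{-1}{\rm tr}\,\Gamma+O_*(\eta^{-1/2})$. Altogether,
\begin{equation}\label{drift}
\begin{gathered}
D_j=\Delta_\eta h_j+S_j+O_*(\eta^{-1/2}),\\
S_j=\tfrac13\big[\Gamma(v,v)+\Gamma(v,\bar v)+\Gamma(\bar v,\bar v)-2\eta^{-1}{\rm tr}\,\Gamma\big].
\end{gathered}
\end{equation}
The weights in $\bar h_j$ were chosen to make the three quadratic coefficients equal.

\head{The divergence of the quadratic term}
We now use components in an orthonormal frame, and $\nabla$ denotes the Levi-Civita derivative.
For a tangent vector $v$ at $y$, set
\[
\Psi(y,v)=\tfrac13\Gamma_{\alpha\beta\gamma}v^\alpha v^\beta v^\gamma-\eta^{-1}\Gamma_{\alpha\beta\beta}v^\alpha .
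\]
The covariant derivatives of $v$ and $\bar v$ with respect to $h_j$ are
$-\eta^{-1}{\rm Id}+O_*(1)$ and $\eta^{-1}{\rm Id}+O_*(1)$. Since $\Gamma$ is totally symmetric,
the identity $(v^2+v\bar v+\bar v^2)(v-\bar v)=v^3-\bar v^3$ applies to it. Thus the $j$-th term
of the sum defining $\delta S$ equals
\[
\Psi(h_j,v)-\Psi(h_j,\bar v)
+\tfrac13\nabla_\alpha\Gamma_{\alpha\beta\gamma}
\big(v^\beta v^\gamma+v^\beta\bar v^\gamma+\bar v^\beta\bar v^\gamma-2\eta^{-1}{\rm Id}^{\beta\gamma}\big)
+O_*(\eta^{-1/2}).
\]
Let $V_j$ be this term minus $\Psi(h_j,v_j)-\Psi(h_{j-1},v_{j-1})$. Then $\delta S=\sum_jV_j$.

The vector $\bar v_j$ is the parallel transport of $v_{j-1}$ along the geodesic from $h_{j-1}$ to
$h_j$. Therefore, up to $O_*(\eta^{-1/2})$, the difference
$\Psi(h_j,\bar v_j)-\Psi(h_{j-1},v_{j-1})$ is obtained from $\Psi(h_j,\bar v_j)$ by replacing
$\Gamma$ with $\eta\,\bar v^\lambda\nabla_\lambda\Gamma$.

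Introduce the rescaled normal coordinates centred at $y=h_{j-1}$,
\begin{equation}\label{normal}
z_k=\eta^{-1/2}\sigma(y)^{-1}\log_yh_{j-1+k},\qquad \zeta_k=z_k-z_{k-1}.
\end{equation}
We have shown that $V_j=\eta^{-1}P+O_*(\eta^{-1/2})$, where, in terms of Wick products and with
coefficients evaluated at $y$,
\begin{align*}
3P&=-\nabla_\lambda\Gamma_{\alpha\beta\gamma}\,\zeta_1^\lambda\,\wick{\zeta_1^\alpha\zeta_1^\beta\zeta_1^\gamma}
+\nabla_\alpha\Gamma_{\alpha\beta\gamma}\,\wick{\zeta_2^\beta\zeta_2^\gamma+\zeta_2^\beta\zeta_1^\gamma+\zeta_1^\beta\zeta_1^\gamma}\\
&=-\nabla_\lambda\Gamma_{\alpha\beta\gamma}\,\wick{\zeta_1^\lambda\zeta_1^\alpha\zeta_1^\beta\zeta_1^\gamma}
+\nabla_\alpha\Gamma_{\alpha\beta\gamma}\,\wick{\zeta_2^\beta\zeta_2^\gamma+\zeta_2^\beta\zeta_1^\gamma-2\zeta_1^\beta\zeta_1^\gamma}.
\end{align*}
In the Gaussian setting of Lemma \ref{ibp}, the last term has conditional mean zero given $z_2$.
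Hence $P$ satisfies the hypothesis of that lemma with $d=4$.

We need one more order of the expansion, but only its parity. The function $\omega_1$ of Theorem
\ref{hk} contributes $O_*(1)$ to $V_j$. What remains is a sum of terms
$\eta^{-k}F_k(h_{j-1},h_j,h_{j+1})$, with $k\le3$ an integer and $F_k$ smooth and independent of
$\eta$. Expand $F_k$ to degree $2k-1$ in $\eta^{1/2}(z_1,z_2)$. Half-integer powers of $\eta$ come
with monomials of odd degree, so
\begin{equation}\label{V}
V_j=\eta^{-1}P(y;z_1,z_2)+\eta^{-1/2}Q(y;z_1,z_2)+O_*(1).
\end{equation}
Here $Q$ is an odd polynomial in $(z_1,z_2)$ of degree at most five, with coefficients smooth in
$y$. Lemma \ref{ibp} applies to it with $d=1$.

\head{Integration by parts}
Let $L$ be a power of two with $\eta^{-2/5}\le L<2\eta^{-2/5}$. For each $j$, apply Lemma
\ref{ibp} to $\eta^{-1}P$ and to $\eta^{-1/2}Q$. Through (\ref{normal}), the resulting fields
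$w^l$ become vector fields in $h$ that act on the sites $j,\dots,j+2l-2$. They leave $y=h_{j-1}$
fixed, so $y$ is only a parameter when we compute their divergence. Let $w$ be the sum of all
these fields over $j$ and $l$.

On $\cU_n$ we have $z_l/\sqrt l=O_*(1)$. For a given $l$, each site is affected by at most $2l$
values of $j$. Also, the passage from $z$ to $h$ multiplies lengths by $O(\eta^{1/2})$. Hence
\begin{equation}\label{w}
w_j=O_*\Big(\eta^{1/2}\sum_l l\,\big(\eta^{-1}l^{-3/2}+\eta^{-1/2}\big)\Big)=O_*(\eta^{-1/2}).
\end{equation}

We next compare $\delta$ with $\delta^0$. In unscaled normal coordinates, the smooth function
$d_g(\xi,\xi')^2-|\xi-\xi'|^2$ vanishes to second order on the diagonal and to fourth order at the
origin. Its gradient is therefore $O(|\xi-\xi'|(|\xi|+|\xi'|)^2)$. The gradient of the logarithm
of the volume density is $O(|\xi|)$. Together with Theorem \ref{hk}, this shows that for $0<k<2l$
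the logarithmic derivative in $z_k$ of the density of $\mu_n$, written in the coordinates
(\ref{normal}), equals
\[
z_{k+1}-2z_k+z_{k-1}+O_*(l\eta).
\]
Thus $\delta w^l-\delta^0w^l=O_*(l^2\eta|f_l|)$. By (\ref{V}) and Lemma \ref{ibp}, each $j$
contributes to $\delta(S-w)$ at most
\[
O_*\big(1+\eta^{-1}L^{-2}+\eta^{-1/2}L^{-1/2}+L^{1/2}+\eta^{1/2}L^2\big)=O_*(\eta^{-3/10}).
\]
There are $\eta^{-1}$ sites. In view of (\ref{drift}) and (\ref{w}), the field $Y=S-w$ satisfies
(\ref{goal}). It is smooth near the closure of $\cU_n$, and we extend it smoothly from $\cU_n$ to
the whole space.

\head{Step 3: a lattice process that converges to the profile}
Take a large integer $n_0$ and set, for $n\ge n_0$,
\[
t=2^{-33n_0/25},\qquad s_n=t-2^{-33n/25},\qquad \tau=\tau_n=s_{n+1}-s_n .
\]
Thus $\tau$ is a constant multiple of $\eta^{33/25}$. What matters is that
$\frac{13}{10}<\frac{33}{25}<\frac43$. The constants below do not depend on $n$ or $n_0$.

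Let $A=\{f:\sup|f|<R/2\}$, and let $f$ be a random loop with law $\mu(\cdot\cap A)/\mu(A)$,
independent of $W$. Let $H(0)$ be its restriction to the lattice of level $n_0$. We start
(\ref{spde}) from the piecewise linear interpolation of $H(0)$. Put $q=9/\kappa$. The upper bound
in Theorem \ref{hk} gives $\|f(x)-f(y)\|_q\le C|x-y|^{1/2}$. By Burkholder's inequality,
\begin{equation}\label{holder}
\|u(s,x)-u(s,y)\|_q\le C|x-y|^{1/2},\qquad 0\le s\le t.
\end{equation}

On $[s_n,s_{n+1}[$ the process $H$ lives on the lattice of level $n$. Let $W_j(s)$ be
$\eta^{-1/2}$ times the integral of the noise over the product of $[s_n,s]$ and the $j$-th cell.
These are independent standard Brownian motions. Set
\[
e_n=H(s_n)-u(s_n),\qquad \chi(s)=1\wedge\frac{2(s_{n+1}-s)}{\tau},\qquad
c(s)=\chi'(s)\,G^n_{s-s_n}e_n,
\]
and solve
\[
dH_j=(\Delta_\eta H_j+c_j)\,ds+\sqrt{2/\eta}\;\sigma(\bar H_j)\,dW_j .
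\]

At time $s_{n+1}$ we keep the old values and insert the values $\frac12(H_j+H_{j+1})+\xi_j$ at the
midpoints, using randomness independent of everything else. If $H(s_{n+1}-)\in\cU_n$, we draw them
from the conditional law of $\mu_{n+1}$ given the old values. Otherwise we take the $\xi_j$
independent with law $N(0,\eta\,{\rm Id})$. In both cases, conditionally on the past, the $\xi_j$
are independent and
\begin{equation}\label{mid}
\|\xi_j\|_q\le C\eta^{1/2},\qquad |E\xi_j|\le C\eta^{1-6\kappa}.
\end{equation}
To check this in the first case we use Theorem \ref{hk}. For $|\xi|\le\eta^{1/2-2\kappa}$, the
density of $\xi_j$ is that of $N(0,\frac\eta4a(H_j))$ times $1+O(\eta^{1/2-6\kappa})$. For larger
$|\xi|$ it is at most $C\eta^{-m/2}\exp(C\eta^{-2\kappa}-|\xi|^2/(C\eta))$, which is negligible.

\head{The pointwise error}
For $s\in[s_n,s_{n+1}[$, the mild formulas give
\begin{align}\label{err}
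H(s)-u(s)={}&\chi(s)G^n_{s-s_n}e_n+\tilde G_{s-s_n}u(s_n)
+\sqrt2\int_{s_n}^s\tilde G_{s-r}\,\sigma(u)\,dW\nonumber\\
&+\sqrt2\int_{s_n}^sG^n_{s-r}\big(\sigma(\bar H)-\sigma(u)\big)\,dW.
\end{align}
Let $M_n$ be the supremum of $\|H(s,x)-u(s,x)\|_q$ over $[s_n,s_{n+1}[\,\times\IT$, which is
finite because $\sigma$ is bounded. Let $\epsilon_n=\sup_x\|e_n(x)\|_q$.

Since $\tilde G_r$ annihilates constants, (\ref{llt}) and (\ref{holder}) bound the second and
third terms of (\ref{err}) by $C\eta^{1/2}$ in $L^q(\Omega)$. The fourth is bounded by
$C\tau^{1/4}(M_n+\eta^{1/2})$. The first vanishes at $s_{n+1}$. Using also (\ref{mid}), we get
\[
M_n\le\epsilon_n+C\eta^{1/2}+C\tau^{1/4}M_n,\qquad
\epsilon_{n+1}\le C\eta^{1/2}+C\tau^{1/4}M_n .
\]
Since $\epsilon_{n_0}\le C2^{-n_0/2}$, induction shows that for $n_0$ large
\begin{equation}\label{strong}
M_n\le C\eta^{1/2}\qquad\text{for all }n\ge n_0.
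\end{equation}

Cut $[s_n,s_{n+1}[$ into at most $\eta^{-6}$ pieces of length at most $\eta^6$. On each piece, the
oscillation of $H_j$ has $L^q$-norm $O(\eta^2)$. We apply (\ref{holder}), (\ref{strong}), Markov's
inequality and a union bound over the pieces and the pairs of sites. Outside an event of
probability at most $C\eta^{\kappa q-8}=C\eta$, we have
\begin{equation}\label{good}
|H_i(s)-H_j(s)|\le\tfrac12\eta^{-\kappa}|x_i-x_j|^{1/2},\qquad
|H_j(s)-u(s',x_j)|\le\eta^{1/2-\kappa},
\end{equation}
for all $i,j$ and all $s\in[s_n,s_{n+1}[$. Here $s'$ is the left end of the piece containing $s$.
By the Borel--Cantelli lemma, the piecewise linear interpolation of $H(s_n)$ converges uniformly
to $u(t)$, almost surely.

\head{The cost of the control}
We claim that
\begin{equation}\label{cost}
E\int_{s_n}^{s_{n+1}}\|c(s)\|^2ds\le Cn\,\eta^{1/50}.
\end{equation}
The control acts only on the second half of the interval. By (\ref{llt}) and (\ref{strong}), the
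left-hand side is at most
\[
2\tau^{-1}E\|G^n_{\tau/2}e_n\|^2\le C\tau^{-1}\big(E\|G_{\tau/2}e_n\|^2+\eta^3\tau^{-1}\big).
\]
For $n>n_0$, $e_n$ is the sum of five terms. Three come from (\ref{err}) at the end of the previous
interval, and two from the refinement. We bound $E\|G_{\tau/2}(\cdot)\|^2$ for each of them. The
values of $\eta$ and $\tau$ at consecutive levels are comparable.
\begin{enumerate}
\item The second term of (\ref{err}) gives $C\eta^2\tau^{-1/2}$, by (\ref{llt}) and
(\ref{holder}).
\item The third term gives, in terms of the Hilbert--Schmidt norm,
\[
C\|G_{\tau/2}\|_{HS}^2\int_0^{1}\|\tilde G_r\|_{L^2\to L^2}^2\,dr\le Cn\,\eta^2\tau^{-1/2}.
\]
\item The fourth term gives $C\eta\tau^{1/2}$, by (\ref{strong}).
\item Inserting the values $\frac12(H_j+H_{j+1})$ adds a function whose mean on each new cell is
zero and whose mean square is $O(\eta)$. It is annihilated by $G^n_{\tau/2}$, so (\ref{llt}) gives
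$C\eta^3\tau^{-1}$.
\item By (\ref{mid}) and conditional independence, the $\xi_j$ give
$C\eta^{2-12\kappa}+C\eta^2\tau^{-1/2}$.
\end{enumerate}
For $n=n_0$, the function $e_n$ has mean zero on each $[x_j,x_{j+1}]$, and the bound in item 4
holds after a translation by $\eta/2$. After division by $\tau$, the largest of these terms is
$Cn\eta^2\tau^{-3/2}=Cn\eta^{1/50}$. This proves (\ref{cost}).

\head{Step 4: change of measure}
On $[s_n,s_{n+1}[$ set
\[
\theta_j=\sqrt{\eta/2}\;\sigma(\bar H_j)^{-1}\big(D_j(H)-Y_j(H)-\Delta_\eta H_j-c_j\big),
\]
\[
\mathcal E_n(s)=\exp\Big(\sum_j\int_{s_n}^s\theta_j\cdot dW_j
-\frac12\sum_j\int_{s_n}^s|\theta_j|^2dr-\int_{s_n}^s\delta Y(H)\,dr\Big).
\]
Let $\Lambda_n$ be the density of the conditional law of the midpoints under $\mu_{n+1}$ with
respect to the law actually used, evaluated at the values drawn. It is positive, and it equals one
if $H(s_{n+1}-)\in\cU_n$. Put $Z_n=\prod_{n_0\le k<n}\mathcal E_k(s_{k+1})\Lambda_k$. We prove by
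induction that
\begin{equation}\label{dom}
\mu(A)\,E[Z_n\,\phi(H(s_n))]\le\int\phi\,d\mu_n\qquad\text{for all Borel }\phi\ge0 .
\end{equation}

This is clear for $n=n_0$. Assume it for $n$, and take $\phi\ge0$ smooth, with compact support in
an open ball $\mathcal B$. Let $\Phi\ge0$ solve
\[
\partial_s\Phi+\mathcal L\Phi-\delta(\Phi Y)=0\ \text{ in }\mathcal B,\qquad
\Phi=0\ \text{ on }\partial\mathcal B,\qquad\Phi(s_{n+1})=\phi .
\]
The outward conormal derivative of $\Phi$ is non-positive. The divergence theorem therefore gives
$\int_{\mathcal B}\Phi(s_n)\,d\mu_n\le\int\phi\,d\mu_n$. By It\^o's formula, the process
$\mathcal E_n(s)\Phi(s,H(s))$, stopped when $H$ leaves $\mathcal B$, is a non-negative local
martingale. We use the induction hypothesis and let $\mathcal B$ increase, to obtain
\[
\mu(A)\,E\big[Z_n\,\mathcal E_n(s_{n+1})\,\phi(H(s_{n+1}-))\big]\le\int\phi\,d\mu_n .
\]
This extends to all Borel $\phi\ge0$. The definition of $\Lambda_n$ then gives (\ref{dom}) for
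$n+1$.

Set $Z=\liminf_nZ_n$. Let $\phi\ge0$ be a bounded continuous function on
$\mathcal C(\IT;\IR^m)$ with bounded support. Apply (\ref{dom}) to its composition with linear
interpolation. Fatou's lemma on the left and dominated convergence on the right yield
\begin{equation}\label{dom2}
\mu(A)\,E[Z\,\phi(u(t))]\le\int\phi\,d\mu .
\end{equation}
Since $\mu$ is finite on bounded sets, (\ref{dom2}) holds for all Borel $\phi\ge0$.

If $H$ stays in $\cU_n$ during $[s_n,s_{n+1}[$, then by (\ref{goal})
\begin{equation}\label{small}
\sum_j\int_{s_n}^{s_{n+1}}|\theta_j|^2ds\le C\eta^{3/10}+C\int_{s_n}^{s_{n+1}}\|c\|^2ds,\qquad
\int_{s_n}^{s_{n+1}}|\delta Y(H)|\,ds\le C\eta^{1/100}.
\end{equation}

We first show that $\nu\ll\mu$. On the event $\{\sup|u(t)|<R\}$, (\ref{good}) implies that almost
surely, for all large $n$, (\ref{small}) holds and $\Lambda_n=1$. By (\ref{cost}), the quantities
in (\ref{small}) are then summable in $n$. Hence the stochastic integrals in $\log Z_n$ converge,
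and $Z>0$ almost surely on this event. By (\ref{dom2}) and Step 1, every $\mu$-null subset of
$\{f:\sup|f|<R\}$ is $\nu$-null. Since $R$ is arbitrary, $\nu\ll\mu$.

For the converse, let $n_0\to\infty$. Then $\sup_{s\le t}\sup_x|u(s,x)-f(x)|\to0$ in probability.
By (\ref{good}), with probability tending to one, (\ref{small}) holds and $\Lambda_n=1$ for all
$n\ge n_0$. Together with (\ref{cost}), this shows that $Z\to1$ in probability. Also
$P(u(t)\in A)\to1$, because $A$ is open. Now let $N\subset A$ be $\nu$-null. By Step 1 and
(\ref{dom2}),
\[
\mu(A\setminus N)\ge\mu(A)\,E[Z\,1_{A\setminus N}(u(t))]=\mu(A)\,E[Z\,1_A(u(t))].
\]
The lower limit of the right-hand side is at least $\mu(A)$, so $\mu(N)=0$. Letting $R\to\infty$,
we obtain $\mu\ll\nu$. This proves (a).

\begin{remark}
If we had estimated $S$ by its size, taking $Y=0$, the first bound in (\ref{small}) would contain
$\tau\eta^{-2}$. Item 3 above contributes $\eta\tau^{-1/2}$. No relation between $\tau$ and $\eta$
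makes both of them summable. Statement (b) shows that this obstruction is real when
$\cN\ne\emptyset$.
\end{remark}

\head{Step 5: the singular case}
We drop the assumption $\cN=\emptyset$. The first assertion of (b) follows from Step 1, which also
allows us to take $t=1$ and $u_0=0$. Fix indices $\alpha_0,\alpha_1,\alpha_2$ and a closed interval
$I$ in the interior of $J$. Define
\[
T_n(f)=\eta^{-1}\sum_{x_j\in I}\ \prod_{i=0}^2\big(f^{\alpha_i}(x_{j+i+1})-f^{\alpha_i}(x_{j+i})\big).
\]
For $i\in\{0,1,2\}$, let $i',i''$ be the other two elements. Put $a_i=a^{\alpha_{i'}\alpha_{i''}}$
and $\Theta_i=a^{\alpha_i\lambda}\partial_\lambda a_i$. We shall find a universal constant $K>0$
such that
\begin{equation}\label{weak}
\begin{aligned}
&T_n\to0&&\text{weakly in }L^2(\mu_J),\\
&T_n\to K\int_I(\Theta_2-\Theta_0)(f(x))\,dx&&\text{weakly in }L^2(\nu).
\end{aligned}
\end{equation}

This implies (b). Indeed, the two limits agree almost everywhere for the minimum of $\mu_J$ and
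the law of $u(1)|_J$. Letting $I$ run through a countable family, we see that $\Theta_2-\Theta_0$
vanishes along almost every path for that measure, for all choices of indices. But
\[
a^{\alpha\alpha'}\partial_{\alpha'}a^{\beta\gamma}
=-a^{\alpha\alpha'}a^{\beta\beta'}a^{\gamma\gamma'}\partial_{\alpha'}g_{\beta'\gamma'},
\]
so such paths avoid $\cN$.

Under $\mu_J$ we have $T_n=\int\psi_n\,dX^{\alpha_2}$, where $\psi_n$ is predictable and bounded in
$L^2(\Omega\times J)$. Moreover, $\psi_n(x)$ has conditional mean zero given the path up to
$x-2\eta$. Testing against simple predictable processes shows that $\psi_n\to0$ weakly. Stochastic
integration is a bounded linear map, so the first line of (\ref{weak}) follows.

\head{Expansion of the cubic term}
Write $r=1-s$ and consider the martingales $U_j(s)=(G_ru(s))(x_j)$. For fixed $j$, let $M_i$ be the
component $\alpha_i$ of $U_{j+i+1}-U_{j+i}$, and set
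\[
k_i(r,y)=G_r(x_{j+i+1},y)-G_r(x_{j+i},y),\qquad
C_i(r)=2\int_0^r\!\!\int_\IT k_{i'}k_{i''}\,dy\,dr' .
\]
The number $C_i(\infty)$ is the covariance of two non-overlapping increments of a Brownian bridge,
that is, $-\eta^2$. Also $\|k_i(r)\|^2\le C(r^{-1/2}\wedge\eta^2r^{-3/2})$. Hence, for $r\le1$ and
any $q$,
\begin{equation}\label{bds}
\begin{gathered}
|C_i(r)|\le C\eta^2(r+\eta^2)^{-1/2},\qquad \|M_i(s)\|_q\le C\eta(r+\eta^2)^{-1/4},\\
\|u(s,y)-U_j(s)\|_q\le C\big(|y-x_j|^{1/2}+r^{1/4}\big).
\end{gathered}
\end{equation}
The process
\[
N_j(s)=M_0M_1M_2+\sum_iC_i(r)\,a_i(U_j)\,M_i
\]
starts at zero, and $T_n(u(1))=\eta^{-1}\sum_{x_j\in I}N_j(1)$. We expand it by It\^o's formula.

By (\ref{bds}), the integrand of its martingale part at $(s,y)$ has $L^2(\Omega)$-norm at most
\[
C\eta^2(r+\eta^2)^{-1/2}\Big[\sum_i|k_i(r,y)|+\eta(r+\eta^2)^{-1/4}G_r(x_j,y)\Big].
\]
Sum this over $j$ and multiply by $\eta^{-1}$. The squared $L^2(dy)$-norm of the result is at most
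$C\eta^2r^{-2}$ for $r\ge\eta^2$, and at most $C\eta^{-1}r^{-1/2}$ for $r\le\eta^2$. Thus the
martingale part of $T_n$ is bounded in $L^2(\Omega)$. Its conditional expectation given
$\cF_{1-\varepsilon}$ tends to zero for every $\varepsilon>0$, where $(\cF_s)$ is the filtration
of the noise. Therefore it converges weakly to zero.

The drift of $N_j$ is $\sum_i(B_i^{(1)}+B_i^{(2)}+B_i^{(3)})$, with
\begin{align*}
B_i^{(1)}&=2M_i\int k_{i'}k_{i''}\,[a_i(u(s,y))-a_i(U_j)]\,dy,\\
B_i^{(2)}&=2C_i\,\partial_\lambda a_i(U_j)\int G_r(x_j,y)\,k_i\,a^{\lambda\alpha_i}(u(s,y))\,dy,\\
B_i^{(3)}&=C_iM_i\,\partial_\beta\partial_\lambda a_i(U_j)\int G_r(x_j,y)^2a^{\beta\lambda}(u(s,y))\,dy.
\end{align*}
Put $r=\eta^2\varrho$. By (\ref{bds}), the first two terms have $L^2(\Omega)$-norm at most
$C(\varrho^{-1/2}\wedge\varrho^{-3/2})$. The third has norm at most
$C\eta^{1/2}(\varrho^{-1/2}\wedge\varrho^{-5/4})$. Since
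$\eta^{-1}\sum_j\int ds=\eta\sum_j\int d\varrho$, the drift part of $T_n$ is bounded in
$L^2(\Omega)$, and $B_i^{(3)}$ does not contribute to the limit. By dominated convergence, it
remains to find the limit of $E[F(B_i^{(1)}+B_i^{(2)})]$ when $\varrho$ is fixed, $x_j\to x$, and
$F$ is bounded and $\cF_{1-\varepsilon}$-measurable.

\head{The limiting constant}
From now on $G$, $k_i$ and $C_i$ denote the corresponding objects on the line, with $\eta=1$ and
$j=0$. Let $\varphi_i(y)$ be the length of $[i,i+1]\,\cap\,]-\infty,y]$, and let
$\Xi_i(\varrho)=(G_{2\varrho}\varphi_i)(0)$. Then $\Xi_i'=-2\int G_\varrho(0,y)k_i\,dy$. By
scaling and the continuity of $u$,
\[
E[FB_i^{(2)}]\to-C_i(\varrho)\,\Xi_i'(\varrho)\,E[F\Theta_i(u(1,x))].
\]

In $B_i^{(1)}$, take $\varepsilon'<\varepsilon$ and replace the square bracket with
\[
\partial_\lambda a_i(u(1-\varepsilon',x))\,(u(s,y)-U_j)^\lambda .
\]
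By Taylor's formula and (\ref{bds}), the error is $O((\varepsilon')^{1/4})+o(1)$. Next, compute the
conditional expectation of $M_i\,(u(s,x_j+\eta y)-U_j)^\lambda$ given $\cF_{1-\varepsilon'}$ by the
It\^o isometry. The noise before time $1-\varepsilon'$ contributes $O(\eta^2)$. For later times,
the product of the two kernels is integrable after rescaling, and it concentrates at $(1,x)$. So
the factor $a^{\lambda\alpha_i}(u)$ can be evaluated at that point. What remains, after division by
$\eta$, is the covariance of $(G_\varrho B)(i+1)-(G_\varrho B)(i)$ and $B(y)-(G_\varrho B)(0)$,
where $B$ is a two-sided Brownian motion. It equals $(G_\varrho\varphi_i)(y)-\Xi_i(\varrho)$.
Letting $\varepsilon'\to0$, we obtain
\[
E[FB_i^{(1)}]\to\Big(2\int k_{i'}k_{i''}\,G_\varrho\varphi_i\,dy-C_i'\,\Xi_i\Big)E[F\Theta_i(u(1,x))].
\]

On the line, $C_i(0)=C_i(\infty)=0$, so $(C_i\Xi_i)'$ has integral zero. The weak limit of $T_n$ is
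therefore $\sum_iK_i\int_I\Theta_i(u(1,x))\,dx$, where
\[
K_i=2\int_0^\infty\!\!\int_\IR k_{i'}k_{i''}\,G_\varrho\varphi_i\,dy\,d\varrho .
\]
To evaluate $K_i$, let $\mathcal G_\varrho$ be the distribution function of the Gaussian density
$G_\varrho$. For $(y_0,y_1,y_2)$ in the cube $\mathcal Q=[0,1]\times[1,2]\times[2,3]$, put
$\xi=y_{i'}-y_{i''}$ and $\xi'=\frac12(y_{i'}+y_{i''})-y_i$. By the product formula for Gaussian
densities, the inner integral in $K_i$ is the integral over $\mathcal Q$ of
\[
\Big(\frac14\partial_{\xi'}^2-\partial_\xi^2\Big)\big[G_{2\varrho}(\xi)\,\mathcal G_{3\varrho/2}(\xi')\big]
=G_{2\varrho}(\xi)\,G'_{3\varrho/2}(\xi')
-\frac12\partial_\varrho\big[G_{2\varrho}(\xi)\,\mathcal G_{3\varrho/2}(\xi')\big].
\]
The last term contributes nothing, because the three intervals do not overlap. Thus
\[
K_i=2\int_0^\infty\!\!\int_{\mathcal Q}G_{2\varrho}(\xi)\,G'_{3\varrho/2}(\xi')\,dy_0\,dy_1\,dy_2\,d\varrho .
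\]
For $i=2$ we have $\xi'<0$, so $K:=K_2>0$. The reflection $y\mapsto3-y$ gives $K_0=-K_2$ and
$K_1=0$. This proves (\ref{weak}), and with it the theorem. \qed

\noindent{\it Proof of Corollary \ref{local}:} The event $\{u(t,J)\subset\mathcal O\}$ is a
countable union of events
\[
\Omega'=\{u([t',t]\times J'')\subset{\rm int}\,\mathcal K\},
\]
where $0<t'<t$, $J''\subset{\rm D}$ is a compact interval containing $J$ in its interior, and
$\mathcal K\subset\mathcal O$ is compact and convex. Fix one of them. Parabolic rescaling
multiplies $\sigma$ and $b$ by constants, so we may regard $J''$ as a proper arc of $\IT$. We
extend the noise from $J''$ to $\IT$ independently.

We first find $\hat\sigma$ that satisfies (H) and equals $\sigma$ on $\mathcal K$. In general, it
is enough to compose $\sigma$ with a smooth map into $\mathcal O$ that is the identity on
$\mathcal K$ and is constant outside a compact set.

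If $g$ is the Hessian of a function $\psi$ on $\mathcal O$, we must preserve this property. Let
$\chi\in\mathcal C_c^\infty(\mathcal O)$ equal one on an open neighbourhood of $\mathcal K$. Choose
finitely many closed balls, with centres $y_k$ and radii $r_k$, whose intersection contains
$\mathcal K$ and lies in that neighbourhood. Let $\varphi$ be smooth and convex, zero on
$]-\infty,0]$, strictly increasing on $[0,\infty[$ and affine on $[1,\infty[$. For large $\lambda$,
the Hessian $\hat g$ of
\[
\chi\psi+\lambda\sum_k\varphi(|y-y_k|^2-r_k^2)
\]
is uniformly positive definite, constant outside a compact set, and equal to $g$ on $\mathcal K$.
We take for $\hat\sigma$ the product of $\hat g^{-1/2}$ and an extension, obtained as above, of the
orthogonal matrix $g^{1/2}\sigma$.

Let $\vartheta$ be the first time $s\ge t'$ at which $u(s,J'')\not\subset{\rm int}\,\mathcal K$.
Let $U_0$ solve the heat equation on $\IT$, starting from zero at time $t'$, with forcing
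$1_{J''}1_{\{s<\vartheta\}}(b(u)+\sqrt2\,\sigma(u)\dot W)$. Before $\vartheta$, the function
$u-U_0$ solves the homogeneous heat equation in the interior of $J''$, so it is smooth there. Take
a smooth cutoff $\chi_0$ supported in that interior and equal to one on a neighbourhood $J'$ of
$J$. Set $U=U_0+\chi_0(u-U_0)$.

Before $\vartheta$, the field $U$ equals $u$ on $J'$, and its noise coefficient there is
$\hat\sigma(U)$. For $t''\in\,]t',t[$, interior estimates bound its drift after $t''$ by a finite
random variable. We stop $U$ at $t''$ or later, as soon as $U$ or its drift exceeds a level $k$ or
$\vartheta$ is reached, and continue it by the unforced heat equation. If it is stopped at $t''$,
we replace it by zero. Lemma \ref{steer} then applies on $[t'',t]$.

As $k\to\infty$, the events on which no stopping occurs before $t$ cover $\Omega'$. Hence the law of
$u(t)|_J$ on $\Omega'$ is absolutely continuous with respect to the corresponding law for the
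periodic equation with coefficient $\hat\sigma$. The diffusions with coefficients $\sigma$ and
$\hat\sigma$ have the same law on paths in ${\rm int}\,\mathcal K$. Both assertions now follow from
Theorem \ref{main}. \qed

\end{document}
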